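\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\backslash}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\nr}{\operatorname{nr}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\so}{\mathcal{O}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Ade}{\mathbb A}

\newtheorem{theostar}{Theorem}
\renewcommand*{\thetheostar}{\Alph{theostar}}
\newtheorem*{corstar}{Corollary}
\newtheorem*{conjstar}{Conjecture}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
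\numberwithin{equation}{section}

\title{On the optimal rate of convergence of arithmetic three--orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $R$-thin part of a congruence arithmetic hyperbolic three--orbifold of volume $V$ has volume at most $e^{C_\eps R}V^{2/3+\eps}$ for all $R\ge1$. There is no hypothesis on the trace field, the torsion or the cusps. For compact manifolds we obtain the exponent $1/2$. Both exponents are optimal. This proves a conjecture of Fr\k{a}czyk, Hurtado and Raimbault for the group $\PGL_2(\CC)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a lattice in $\PGL_2(\CC)$ and $M=\Gamma\bs\HH^3$ the associated hyperbolic orbifold. We will compare the following invariants of $M$:
\begin{itemize}
\item its volume $\vol M$;
\item the injectivity radius $\inj_x(M)=\frac12\inf_{\gamma\ne1}d(\tilde x,\gamma\tilde x)$ at a point $x$ with lift $\tilde x\in\HH^3$;
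\item the volume of the thin part $M_{\le R}=\{x:\inj_x(M)\le R\}$, which is made of neighbourhoods of the short geodesics, the cusps and the singular locus.
\end{itemize}
A sequence of orbifolds is Benjamini--Schramm (BS) convergent to $\HH^3$ when $\vol M_{\le R}/\vol M$ tends to zero for each $R$ \cite{7S}. This paper determines the exponent in the rate of this convergence for congruence orbifolds.

\subsection{Geometric convergence of congruence orbifolds}

Let $F$ be a number field with exactly one complex place. We write $d$ for its degree and $D_F$ for the absolute value of its discriminant. Let $A$ be a quaternion algebra over $F$ ramified at all real places, and $A^1$ its group of elements of norm one. A lattice in $\PGL_2(\CC)$ is a \emph{congruence lattice} if, for some such $F$ and $A$, it contains up to conjugation the image of $A^1\cap H_0$ for a compact open subgroup $H_0\subset A^1(\Ade_f)$. The field $F$ is then its invariant trace field. All maximal arithmetic lattices are congruence.

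A bound $\vol M_{\le R}\ll(\vol M)^{1-\alpha}$, with some $\alpha>0$, was proven in \cite[Theorem 1.12]{7S} for the congruence covers of a fixed compact manifold. Raimbault \cite[Theorem A]{Rai} obtained such a bound for varying $F$, provided that $F$ is quadratic, or cubic with a further hypothesis on the lattice or on the $2$-torsion of the class group. Fr\k{a}czyk \cite{Fra} treated all degrees for torsion-free lattices, with the bound $(\vol M)^{11/12}D_F^{-4/9}$ for $R$ up to a small multiple of $d$.

In the presence of torsion, BS-convergence was proven without a rate by Fr\k{a}czyk and Raimbault \cite{FR}, and the bound $e^{-cd}\vol M$ by Fr\k{a}czyk, Hurtado and Raimbault \cite[Theorem D]{FHR1}. The last three authors recently established BS-convergence of congruence lattices in every semisimple group. They proposed the following quantitative form \cite[Conjecture 1.1]{FHR2}.

\begin{conjstar}
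For each semisimple Lie group there are $\alpha,c>0$ such that every congruence quotient $M$ of its symmetric space satisfies $\vol M_{\le c\log\vol M}\le(\vol M)^{1-\alpha}$.
\end{conjstar}

\subsection{Results on the thin part}

Our main result applies to all congruence orbifolds.

\begin{theostar}\label{Main1}
For every $\eps>0$ there is a $C$ such that, for every congruence lattice $\Gamma\subset\PGL_2(\CC)$ and every $R\ge1$, the orbifold $M=\Gamma\bs\HH^3$ satisfies
$$
\vol M_{\le R}\le e^{CR}(\vol M)^{2/3+\eps}.
$$
The exponent $2/3$ cannot be lowered.
\end{theostar}

The extremal examples owe their large thin part to their cusps. Without cusps there is a square-root bound.

\begin{theostar}\label{Main2}
For every $\eps>0$ there is a $C$ such that the following holds for all $\Gamma$ and $R$ as above.
\begin{itemize}
\item[(i)] If $M$ is a compact manifold then $\vol M_{\le R}\le e^{CR}D_F^{-1/4}(\vol M)^{1/2+\eps}$. The exponent $1/2$ cannot be lowered.
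\item[(ii)] If $M$ is compact or $\Gamma$ is maximal then $\vol M_{\le R}\le e^{C(R+d)}(\vol M)^{1/2+\eps}$.
\end{itemize}
\end{theostar}

Thus maximal lattices of any fixed degree have exponent at most $1/2$, with no assumption on class groups. The proof of (ii) also applies to the Bianchi groups, for which \cite[Theorem C]{Rai} gives $2/3$. We do not know whether the factor $e^{Cd}$ in (ii), or the $\eps$ in Theorem \ref{Main1}, can be removed.

Let us describe the proofs. As in \cite{Fra}, we bound the thin part by ad\`elic orbital integrals, and we use Bilu's equidistribution theorem for loxodromic elements when $d$ is large. There are two further ingredients.

The first is a square-root bound for the intersection of a semisimple conjugacy class with an arbitrary open subgroup, over any $p$-adic field. We get it by counting pairs $(x,y)$ in the intersection according to the value of $x^{-1}y$, much as one studies the convolution of a spherical measure with itself in Fourier restriction theory. Power-saving bounds of this kind were proven by other methods in \cite{CP,7S,FL,Fra}, and recently for cusps by Zhao \cite{Zhao}, who also counts differences.

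The second concerns torsion. In large degree the volume may be only exponential in $d$, so that losing a constant at each place would change the exponent. Moreover the number of conjugacy classes of involutions involves the class group. We play explicit local constants against a class number bound which contains Odlyzko's discriminant bound, including the contribution of small primes. This bound is a variant of the twin class theorem of Zimmert and Oesterl\'e \cite{Zim,Oe2}.

\subsection{Applications}

\begin{corstar}
The conjecture above holds for $\PGL_2(\CC)$ with any $\alpha<1/3$, and with no $\alpha>1/3$. In particular there is a $c>0$ such that every congruence three--orbifold $M$ has a point of injectivity radius at least $c\log\vol M$.
\end{corstar}

\begin{proof}
For large volumes take $R=c\log\vol M$ in Theorem \ref{Main1}, with $\eps+Cc\le1/3-\alpha$. Finitely many orbifolds remain \cite{Borel}, and they are dealt with by decreasing $c$. The examples of \ref{optimal} exclude $\alpha>1/3$.
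\end{proof}

We also obtain, in Proposition \ref{cusps}, that every congruence three--orbifold has $O_\eps((\vol M)^{2/3+\eps})$ cusps. This exponent is optimal as well.

\subsection{Outline}

Section \ref{global} reduces the problem to local integrals, which are estimated in Section \ref{local}. Section \ref{class} contains the class number bound. In Section \ref{last} we treat in turn closed geodesics, the singular locus and cusps, and we conclude with the extremal examples.

\section{Congruence lattices and a mass inequality}\label{global}

For a finite place $v$ of $F$ we write $\oo_v$ for the ring of integers of $F_v$, $q_v$ for the order of the residue field, and $\zeta_v(s)=(1-q_v^{-s})^{-1}$. We write $N$ for the absolute value of the norm to $\QQ$. The reduced trace, reduced norm and conjugation of $A$ are $\tr$, $\nr$ and $x\mapsto\bar x$, and $\langle x,y\rangle=\tr(x\bar y)$.

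\subsection{Description of congruence lattices}

Let $\Gamma$ be a congruence lattice. It lies in the commensurator $A^\times/F^\times$ (see \cite[Chapters 8 and 11]{MR} for this subsection). Let $S$ be the image of $\nr:\Gamma\to F^\times/F^{\times2}$, and let $\Gamma_1$ be the group of elements of $A^1$ whose image is in $\Gamma$. The covolumes $V$ of $\Gamma$ and $V_1$ of $\Gamma_1$ are related by $V_1=|S|V$. Let $H$ be the closure of $\Gamma_1$ in $A^1(\Ade_f)$. It is normalised by $\Gamma$. By strong approximation it is compact open and $\Gamma_1=A^1\cap H$.

At a finite place where $A$ splits, $\Gamma$ fixes a vertex or the midpoint of an edge in the Bruhat--Tits tree. Let $T$ be the finite set of finite places where $A$ ramifies or $\Gamma$ fixes no vertex. Then $\Gamma$ normalises an order $\so\subset A$ such that $\so_v\cong M_2(\oo_v)$ for $v\notin T$, while for $v\in T$ the order $\so_v$ is an Iwahori order or the maximal order of a division algebra. We have $H\subset\prod_v\so_v^1$, with equality if $\Gamma$ is maximal. The orbifold $M$ is non-compact exactly when $A=M_2(F)$, which forces $d=2$.

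The \emph{density} of a $\Gamma_1$-invariant set $\Omega\subset\HH^3$ is $\vol(\Gamma_1\bs\Omega)/V_1$. It equals $\vol(\Gamma\bs\Omega)/V$ when $\Omega$ is $\Gamma$-invariant.

\subsection{Measures}\label{measures}

At any place we give $A_v$ the measure $dx=|\det\langle e_i,e_j\rangle|_v^{1/2}dx_1\cdots dx_4$, where the $x_i$ are the coordinates in a basis $(e_i)$. Given $s\ne0$ and $t$ with $\delta:=4-t^2/s\ne0$, let $Q$ be the quadric $\{\nr=s,\ \tr=t\}$ and put
$$
\mu_v=\frac{dx}{|s|_v\,|d\nr|}\quad\text{on }\{\nr=s\},\qquad
\omega_v=\frac{dx}{|s|_v^{1/2}\,|d\nr\wedge d\tr|}\quad\text{on }Q.
$$
We regard $\omega_v$ as a measure on $\{\nr=s\}$ supported on $Q$. Multiplication by scalars preserves these families of measures, and $\mu_v$ is a translate of the Haar measure $\mu_v$ of $A_v^1$. At a real place $Q$ is empty or a sphere of measure $2\pi|\delta|_v^{1/2}$. At finite places $\mu_v(\so_v^1)$ equals $1-q_v^{-2}$ for $v\notin T$ and $(q_v\pm1)/q_v^2\le2/q_v$ for $v\in T$. Let $\mu$ be the product of the $\mu_v$ over the finite places. Borel's volume formula \cite{Borel}, \cite[11.1]{MR} reads
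\begin{equation}\label{volume}
V_1=\frac{D_F^{3/2}}{(4\pi^2)^{d-1}\mu(H)}.
\end{equation}

The group $H$ need not be a product, and we deal with this as follows. Let $K$ be a compact open subgroup of a restricted product of groups $G_v$, and enumerate the factors. The \emph{slice} $K_v$ is the projection to $G_v$ of the group of elements of $K$ which are trivial in all earlier factors. Once the earlier coordinates of an element of a coset $yK$ are fixed, its $v$-th coordinate ranges over a single coset of $K_v$. Hence for every product measure
\begin{equation}\label{slice}
\Big(\prod_vm_v\Big)(yK)\le\prod_v\sup_{y'\in yK}m_v(y'_vK_v),
\end{equation}
with equality for Haar measures.

\subsection{Covolume}

\begin{lem}\label{poly}
The numbers $e^d$, $D_F$, $\mu(H)^{-1}$, $\prod_{v\in T}q_v$ and $V_1$ are $\ll V^{O(1)}$, with absolute constants.
\end{lem}

\begin{proof}
Chinburg and Friedman \cite[Lemma 4.3]{CF} proved that $V\gg e^{0.37d}$. The elements of $S$ have even valuation outside $T$. So, if $h_F^{(2)}$ is the order of the $2$-torsion of the class group,
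\begin{equation}\label{sizeS}
|S|\le2^{d+|T|}h_F^{(2)}.
\end{equation}
Each ideal class contains an ideal of norm at most $D_F^{1/2}$, whence $h_F^{(2)}\le D_F\zeta_F(2)\le2^dD_F$. Also $\mu(H)\le\prod_T2/q_v$, and $O(d)$ places have $q_v<8$, so $2^{|T|}\le e^{O(d)}\mu(H)^{-1/2}$. Now \eqref{volume} gives $(D_F/\mu(H))^{1/2}\le e^{O(d)}V$, and the lemma follows.
\end{proof}

From now on $R\ge1$, the number $\eps>0$ is small and fixed, and $\sigma=1+\eps$. We denote by $C_\eps$ various constants depending only on $\eps$, and we write
$$
X\lesssim Y\quad\text{if}\quad X\le e^{C_\eps R}\,V^{O(\eps)}\,Y,
$$
where the constant in $O(\eps)$ is absolute. By Lemma \ref{poly} we have for instance $e^{O(\eps d)}\lesssim1$, $d^{C_\eps}\lesssim1$ and $D_F^\eps\lesssim1$.

\subsection{Elements of given trace}

Let $\gamma\in A^\times$ represent an element of $\Gamma$, let $s=\nr\gamma$, and let $t\in F$ be such that $t^2-4s$ is not a square. Let $\chi$ be the quadratic character of $E=F(\sqrt{t^2-4s})$ and $\mathfrak f$ its conductor. Put
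\begin{equation}\label{lambda}
\lambda_v=\frac{L_v(\sigma,\chi)}{L_v(1,\chi)}\le\frac{1+q_v^{-1}}{1+q_v^{-\sigma}},\qquad
\omega^\chi=\prod_{v\text{ finite}}\lambda_v\omega_v .
\end{equation}
If $A_v$ is split and $s,\delta$ are units then $Q$ is smooth over $\oo_v$ and $\omega_v(Q(\oo_v))=1+\chi(v)/q_v$. Hence
\begin{equation}\label{good}
\lambda_v\omega_v(Q(\oo_v))=(1-q_v^{-2})L_v(\sigma,\chi)\le(1-q_v^{-2})\zeta_v(\sigma),
\end{equation}
and the product defining $\omega^\chi$ converges absolutely. The following is one half of Siegel's mass formula for $Q$.

\begin{prop}\label{mass}
The set of points of $\HH^3$ moved by at most $R$ by some element of $\gamma\Gamma_1$ of trace $t$ has density
$$
\lesssim N(\mathfrak f)^\eps\,\frac{(2\pi)^d}{D_F}\prod_{v\text{ real}}|\delta|_v^{1/2}\cdot\omega^\chi(\gamma H).
$$
\end{prop}

\begin{proof}
Fix $o\in\HH^3$. Let $B\subset Q(\Ade)$ consist of the elements whose finite part lies in $\gamma H$ and whose complex component moves $o$ by at most $R$. The Tamagawa measure of $A^1\bs A^1(\Ade)$ has mass one. By strong approximation it projects to the normalised volume of $\Gamma_1\bs\HH^3$, so the density is at most
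$$
\int_{A^1\bs A^1(\Ade)}\ \sum_{x\in Q(F)}1_B(g^{-1}xg)\,dg .
$$
We unfold this integral. The stabiliser of $x$ is the norm-one torus of $E/F$, which has Tamagawa number $2$ \cite{Ono}. For $a\in A^\times$, the points $x$ and $axa^{-1}$ are conjugate under $A^1$ exactly when $\nr a$ is a norm from $E$, and the same is true locally. By Hasse's norm theorem, distinct rational orbits therefore lie in distinct ad\`elic orbits. The $\omega_v$ come from a rational invariant form, up to factors whose product is $1$. So the quotient of the two Tamagawa measures is, on each ad\`elic orbit,
$$
\nu=D_F^{-1}L(1,\chi)\prod_{v\mid\infty}\omega_v\prod_{v\text{ finite}}L_v(1,\chi)^{-1}\omega_v
$$
(see \cite[Chapter II]{Weil}), and the integral is at most $2\nu(B)$.

Each real place contributes at most $2\pi|\delta|_v^{1/2}$. At the complex place we rescale to $s=1$. The matrices $\left(\begin{smallmatrix}a&b\\c&t-a\end{smallmatrix}\right)$ in question have entries at most $X=e^{O(R)}$, and their measure is
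$$
\ll\int_{|a|\le X}\log^+\frac{X^2}{|a(t-a)-1|}\,da\le e^{O(R)}
$$
uniformly in $t$. Finally, the completed $L$-function of $\chi$ has logarithmic derivative $\sum_z\operatorname{Re}\frac1{u-z}\ge0$ at real $u>1$, the sum being over its zeros. Thus $L(1,\chi)\le e^{O(\eps d)}(D_FN\mathfrak f)^{\eps/2}L(\sigma,\chi)$.
\end{proof}

\section{Local estimates}\label{local}

In this section we fix a finite place and drop it from the notation: $k=F_v$, with integers $\oo$, uniformiser $\varpi$ and residue field of order $q$. We will use the decreasing function
$$
b(q)=\max\Big\{\frac{16(2q+1)}{q^2},\ \frac4{\sqrt q}\Big(1+\frac1{\sqrt q}+\frac1q\Big)^2\Big\}.
$$

\subsection{Norms}

A finite-dimensional ultrametric normed space over $k$ has an orthogonal basis $(e_i)$, and every subspace has an orthogonal complement. We normalise its Haar measure by giving $\bigoplus\oo e_i$ the mass $\prod\|e_i\|$. Then every submanifold has a canonical measure (length, area), and a ball of radius $r$ in dimension $n$ has measure at most $r^n$. The quotient of the ambient measure by $|df_1\wedge\dots\wedge df_j|$ is the canonical measure of the level set divided by $\|df_1\wedge\dots\wedge df_j\|$.

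Let $\so\subset A$ be a maximal or an Iwahori order and $\mathfrak P$ its radical. Then $\mathfrak P^e=\varpi\so$, with $e=1$ for $\so=M_2(\oo)$ and $e=2$ otherwise. Put $\|x\|=q^{-j/e}$ for $x\in\mathfrak P^j\setminus\mathfrak P^{j+1}$. This norm is submultiplicative and invariant under $x\mapsto\bar x$. It is self-dual for $\langle\,,\rangle$, since the dual lattice of $\mathfrak P^j$ is $\mathfrak P^{1-e-j}$, and so its canonical measure is $dx$. An element $x\in A^\times$ normalises $\so$ if and only if $|\nr x|=\|x\|^2$. Multiplication by such an $x$ multiplies norms by $\|x\|$. When $e=2$ there is an orthogonal basis of $A$ with norms $1,1,q^{-1/2},q^{-1/2}$.

The next lemma is a case of a bound of Oesterl\'e \cite{Oe1}.

\begin{lem}\label{quadric}
Let $f\ne0$ be a polynomial of degree at most $2$ on a normed affine space of dimension $n+1$. The non-singular zeros of $f$ in a closed ball of radius $r$ have measure at most $2r^n$.
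\end{lem}

\begin{proof}
The ball is a translate of a lattice, and the norm is at most $r$ times the sup norm of this lattice. So we may work in $\oo^{n+1}$ with the sup norm, and assume that $f$ is integral with reduction $\bar f\ne0$. It suffices to show that its zeros meet at most $\deg(\bar f)q^{nj}$ classes modulo $\varpi^j$, which is clear for $j=0$. If $a$ is a zero of $\bar f$ of multiplicity $m_a$, then the primitive multiple of $f(a+\varpi X)$ has reduction of degree at most $m_a$. The Schwartz--Zippel inequality with multiplicities, $\sum_am_a\le\deg(\bar f)q^n$, gives the claim by induction on $j$.
\end{proof}

\subsection{Semisimple classes}

\begin{prop}\label{semisimple}
Let $\so$ be a maximal order, $H\subset\so^1$ an open subgroup and $y_0\in\so^\times$. Let $s=\nr y_0$, and let $t\in\oo$ with $\delta\ne0$. Put $\beta=\omega(y_0H)$ and $\mu=\mu(H)$.
\begin{itemize}
\item[(i)] We have $\beta^2\ll|\delta|^{-1}\mu\,(1+\log\frac1\mu)$, with an absolute constant. If $q\ge3$ then $\beta^3\le24|\delta|^{-3/2}\mu$.
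\item[(ii)] Suppose that $H\ne\SL_2(\oo)$. Then $\mu\le2/q$. If moreover $|\delta|=1$ then $\beta^3\le b(q)\mu$, and $b(q)$ can be replaced by $4q^{-1/2}+12q^{-2}$ when $A$ is split and $q\ge5$.
\end{itemize}
\end{prop}

\begin{proof}
Here $Q$ stands for $Q\cap\so$.

\emph{Balls.} The measure $\omega$ is the area divided by $\|1\wedge x\|=\dist(x,k)$. Since $|\delta|=|\nr(x-\bar x)|\le\dist(x,k)^2$, Lemma \ref{quadric} shows that a ball of radius $r$ has $\omega$-measure at most $2|\delta|^{-1/2}r^2$. If $|\delta|=1$ and $r<1$ the bound improves to $r^2$. Indeed, two points $x+a,x+a'$ of $Q$ in the ball around $x\in Q$ satisfy $|\langle x,a-a'\rangle|=|\nr a-\nr a'|\le r\|a-a'\|$, so this part of $Q$ projects isometrically into a disc of the tangent plane at $x$.

\emph{Pairs.} For $x,y\in Q$ put $J(x,y)=\|1\wedge x\wedge y\|$. Write $y=xg$ with $g\in\so^1$, a substitution which preserves $\mu\otimes\mu$. For fixed $g$, the point $x$ lies on the curve
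$$
C_g=\{\nr x=s,\ \tr x=t,\ \tr(xg)=t\}.
$$
The differentials of these three functions are dual to $x$, $1$ and $\bar g$. Multiplying on the right by $\bar x$ and conjugating, we find $\|x\wedge1\wedge\bar g\|=J(x,y)$. So on the set where $J\ne0$ we have
\begin{equation}\label{coarea}
J(x,y)\,d\omega(x)\,d\omega(y)=d\mu(g)\,d\operatorname{length}_{C_g}(x),
\end{equation}
and there $C_g$ is the non-singular part of a plane conic.

Put $r(x,y)=\min(\|y-x\|,\|y-\bar x\|)$. We claim that
\begin{equation}\label{jacobian}
J(x,y)\ge|\delta|\,r(x,y).
\end{equation}
The elements $a=y-x$ and $a'=y-\bar x$ have trace zero, and $aa'=yx-xy$. The commutator is an alternating bilinear map of norm at most one on $A/k$, so $\|aa'\|\le J(x,y)$. As $\tr(aa')=0$, we have $\nr a+\nr a'=\nr(x-\bar x)=s\delta$. Thus one of $a,a'$ has an inverse of norm at most $|\delta|^{-1}$, which proves \eqref{jacobian}.

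Let $r<1$ be a non-zero value of the norm and $H_r=\{h\in H:\|h-1\|\le r\}$. The coset $y_0H$ is covered by $[H:H_r]$ balls of radius $r$. If $x,y\in y_0H$, if $x$ lies in a given one of these balls and if $r(x,y)=r$, then $g$ lies in one of two given cosets of $H_r$. By \eqref{coarea}, \eqref{jacobian} and Lemma \ref{quadric}, the pairs in $y_0H\cap Q$ with $r(x,y)=r$ have measure at most
$$
[H:H_r]\cdot2\mu(H_r)\cdot\frac{2r}{|\delta|r}=\frac{4\mu}{|\delta|}.
$$
For $r=1$ we get $2\mu/|\delta|$ in the same way. We sum over $r>q^{-m/e}$ and use the bound on balls for the remaining pairs. With $\beta'=|\delta|^{1/2}\beta\le2$, we obtain for all $m\ge1$
\begin{align}
\beta'^2&\le(4m-2)\mu+4\beta'q^{-m},\label{pairs1}\\
\beta^2&\le(4m-2)\mu+2\beta q^{-2m/e}\qquad\text{if }|\delta|=1.\label{pairs2}
\end{align}

\emph{Proof of (i).} Assume $\beta>0$, and let $m$ be the least integer with $\beta'\ge8q^{-m}$. Then \eqref{pairs1} gives $\beta'^2\le(8m-4)\mu$. Either $\beta'^2\le\mu$ or $m\ll1+\log\frac1\mu$, which proves the first bound. Moreover $\beta'^3/\mu\le(8m-4)\min(2,8q^{1-m})$, and this is at most $24$ when $q\ge3$.

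\emph{Proof of (ii).} Let $A$ be split. The group $\SL_2(\oo)$ is generated by the conjugates of its upper unipotent subgroup, so a non-trivial character of the latter occurs in $\CC[\SL_2(\oo)/H]$. Its orbit under diagonal matrices has at least $(q-1)/2$ elements. Hence $H$ has index at least $(q+1)/2$, and $\mu\le2/q$.

Suppose that $|\delta|=1$. By \eqref{pairs2} with $m=1$ we have $\beta\le2q^{-1/2}+2q^{-2}$. If $\beta\ge4q^{-2}$ the same inequality gives
$$
\frac{\beta^3}\mu\le\frac{2\beta^2}{\beta-2q^{-2}}\le2\beta+8q^{-2}\le4q^{-1/2}+12q^{-2}.
$$
Otherwise the least $m$ with $\beta\ge4q^{-2m}$ is at least $2$, and $\beta^3/\mu\le(8m-4)4q^{2-2m}\le48q^{-2}$. Both bounds are at most $b(q)$, and the first is the larger for $q\ge5$.

Let $A$ be a division algebra. We know that $\mu\le2/q$. The set $Q$ lies in two classes of the field $\so/\mathfrak P$, so $\beta\le2/q$ when $|\delta|=1$. The least $m$ with $\beta\ge4q^{-m}$ is then at least $2$, and \eqref{pairs2} gives $\beta^3/\mu\le(8m-4)\beta\le\max(24/q,80/q^2)\le b(q)$.
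\end{proof}

\subsection{Involutions}

In the adjoint group the involutions form a plane, and no power of $|2|$ is lost in the preceding argument. Let $\so$ be a maximal or an Iwahori order, and $\mathcal K$ its normaliser in $A^\times/k^\times$. We give $\PP(A)$ the distance $\|x\wedge y\|/\|x\|\|y\|$, for which $\mathcal K$ is open and acts isometrically on both sides. Let $\tilde\mu$ be the canonical measure of $\PP(A)$, and $\tilde\omega$ that of the plane $\Pi=\{\tr=0\}$.

The projection from $\{\nr=s\}$ to $\PP(A)$ is two-to-one onto its image. Above $\mathcal K$ its Jacobian is $|\langle x,x\rangle|/\|x\|^2=|2|$. Hence, on the part of $\mathcal K$ which it covers,
\begin{equation}\label{push}
\mu\text{ and }\omega\text{ push forward to }n\tilde\mu\text{ and }n\tilde\omega,\qquad n=2/|2|.
\end{equation}

\begin{prop}\label{adjoint}
Let $P\subset\mathcal K$ be an open subgroup and $y_0\in\mathcal K$. Put $\beta=\tilde\omega(y_0P)$ and $\mu=\tilde\mu(P)$. Then $\beta^2\ll\mu(1+|\log\mu|)$ with an absolute constant, and
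$$
\frac{4\beta^3}\mu\le\begin{cases}b(q)&\text{if }e=2,\\ \max\{b(q),\,4q/(q-1)\}&\text{if }e=1.\end{cases}
$$
\end{prop}

\begin{proof}
Suppose that a subspace $W$ has an orthogonal basis with $i$ vectors of norm $1$ and $j$ vectors of norm $q^{-1/2}$. Then $\PP(W)$ has measure $[i]q^{-j/2}+[j]q^{-i/2}$, where $[i]=\sum_{0\le l<i}q^{-l}$. So $\mu\le2$, and lines have length at most $1+1/q$. If $e=2$ we also get $\beta\le(1+1/q)q^{-1/2}+1/q$. If $e=1$ then $\Pi\cap\mathcal K$ reduces to the complement of a conic with $q+1$ points, so $\beta\le1$.

For $x,y\in\Pi\cap\mathcal K$ write $y=xg$. For fixed $g\ne1$ the point $x$ lies on the line $\{\tr(xg)=0\}$ of $\Pi$. The form $g\mapsto\tr(xg)$ has norm $\|x\|$, and the form $x\mapsto\tr(xg)$ has norm $\|1\wedge g\|$ on the elements of trace zero. The analogue of \eqref{coarea} is therefore
$$
\dist(x,y)\,d\tilde\omega(x)\,d\tilde\omega(y)=d\tilde\mu(g)\,d\operatorname{length}(x).
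$$
The balls of radius $r<1$ in $\mathcal K$ are the cosets of a normal subgroup $\mathcal K_r$, and a line has length at most $r$ in each of them. The coset $y_0P$ meets $[P:P\cap\mathcal K_r]$ such balls. As before, the pairs in $y_0P\cap\Pi$ at distance exactly $r$ have measure at most $\mu$ for $r<1$, and at most $(1+1/q)\mu$ for $r=1$. So for all $m\ge1$
$$
\beta^2\le(m+1/q)\mu+\beta q^{-2m/e}.
$$
Assume $\beta>0$ and take the least $m\ge1$ with $\beta\ge2q^{-m}$. Then $\beta^2\le2(m+1/q)\mu$, which gives the first assertion. If $m\ge2$ it also gives $4\beta^3/\mu\le16(m+1/q)q^{1-m}\le16(2q+1)/q^2$. If $m=1$ we have
$$
\frac{4\beta^3}\mu\le\frac{4(1+1/q)\beta^2}{\beta-q^{-2/e}}.
$$
The right-hand side increases for $\beta\ge2/q$. Inserting the upper bounds for $\beta$ yields the second term in $b(q)$ if $e=2$, and $4q/(q-1)$ if $e=1$.
\end{proof}

\subsection{Unipotent classes}

For a primitive vector $\xi\in\oo^2$ let $u_\xi(z)$ be the transvection $w\mapsto w+z\det(\xi,w)\xi$. Given an open subgroup $H\subset\SL_2(\oo)$, let $a(\xi)$ be the measure of the group $\{z\in\oo:u_\xi(z)\in H\}$. Let $\bar a(H)$ be its mean for the invariant probability on $\PP^1(k)$. For an Iwahori subgroup $\bar a(H)=2/(q+1)$.

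\begin{prop}\label{unipotent}
With $\mu=\mu(H)$ we have $\bar a(H)\ll\mu^{1/3}(1+\log\frac1\mu)$. If $[k:\QQ_p]\le2$ and $u\ne1$ is a unipotent element of $\SL_2(\oo)$, then a random $\SL_2(\oo)$-conjugate of $u$ lies in a given coset of $H$ with probability at most $16\,\bar a(H)/\|u-1\|$.
\end{prop}

\begin{proof}
Take $\xi_1,\xi_2,\xi_3$ on distinct lines and consider $g=u_{\xi_1}(z_1)u_{\xi_2}(z_2)u_{\xi_3}(z_3)$. Put
$$
\varphi(z_2)=\det(\xi_1,g\xi_3)=\det(\xi_1,\xi_3)+z_2\det(\xi_1,\xi_2)\det(\xi_2,\xi_3).
$$
The map $(z_i)\mapsto g$ is injective where $\varphi\ne0$. Up to translation its partial derivatives are the nilpotent matrices attached to $\xi_1$, $\xi_2$ and $u_{\xi_2}(z_2)\xi_3$. By Vandermonde's formula its Jacobian is $|\det(\xi_1,\xi_2)\det(\xi_2,\xi_3)\varphi(z_2)|$. On at least half of any open subgroup of $\oo$ we have $|\varphi|\ge|\varphi(0)|$, because the complement is empty or a coset of a proper subgroup. Hence
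$$
\mu\ge\tfrac12\,a(\xi_1)a(\xi_2)a(\xi_3)\prod_{i<j}|\det(\xi_i,\xi_j)|.
$$
A subset of $\PP^1(k)$ of measure $m$ contains three points at mutual distance at least $m/3$. So the set $\{a\ge x\}$ has measure $\ll\min(1,\mu^{1/3}/x)$. Integrating over $0<x\le1$ gives the first claim.

A random conjugate of $u$ has the form $u_\xi(c^2z)$, where $|z|=\|u-1\|$, the line of $\xi$ is random and $c$ is an independent random unit. The law of $c^2z$ has density at most $2/(|2z|(1-1/q))\le16/|z|$. Finally, the set of $z'$ for which $u_\xi(z')$ lies in a given coset of $H$ has measure $0$ or $a(\xi)$.
\end{proof}

\section{Class numbers and discriminants}\label{class}

\subsection{Twin classes}

Define weights by
$$
\log w_\sigma(q)=4\log q\sum_{m\ge1}\frac{q^{-m\sigma}}{1+q^{-m(2\sigma-1)}},\qquad
\log w(q)=4\log q\sum_{m\ge1}\frac1{q^m+1}.
$$
For a finite set $\Sigma$ of finite places, let $h_\Sigma$ be the order of the quotient $\mathrm{Cl}_\Sigma$ of the class group by the classes of the primes in $\Sigma$. The first inequality below is a form of the unconditional discriminant bound, see \cite{Odl,TV}. The idea of getting such bounds from a pair of ideal classes is Zimmert's \cite{Zim}, and it was related to explicit formulae by Oesterl\'e \cite{Oe2}. We need a version for $\mathrm{Cl}_\Sigma$, so we give a proof.

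\begin{prop}\label{twin}
If $\eps$ is small enough then, for all $F$ and $\Sigma$,
$$
D_F\gg_\eps60^d\prod_vw_\sigma(q_v),\qquad
h_\Sigma\ll_\eps\bigg(\frac{D_F}{60^d\prod_{v\in\Sigma}w_\sigma(q_v)}\bigg)^{\sigma/2}\prod_{v\notin\Sigma}\zeta_v(\sigma).
$$
\end{prop}

\begin{proof}
For $c\in\mathrm{Cl}_\Sigma$ let $Z_c(z)=\sum N\fa^{-z}$, the sum being over the integral ideals in $c$ prime to $\Sigma$, and let $N_c$ be the least norm which occurs. Put $\Gamma_\RR(z)=\pi^{-z/2}\Gamma(z/2)$ and
$$
G(z)=z(z-1)\frac{\Gamma_\RR(z+1)}{\Gamma_\RR(z)}\cdot D_F^{z/2}\,\Gamma_\RR(z)^d\prod_{v\in\Sigma}\zeta_v(z).
$$
Let $c'$ be the class of the different times $c^{-1}$. By Hecke's functional equation for partial zeta functions, $GZ_c$ is entire of order one and $(GZ_c)(z)=(GZ_{c'})(1-z)$. So $\Psi=G^2Z_cZ_{c'}$ is invariant under $z\mapsto1-z$.

Let $U$ be the harmonic function of polynomial growth on the strip $1-\sigma\le\operatorname{Re}z\le\sigma$ which equals $\log|G(\sigma+iy)|$ at height $y$ on both edges. On the edges we have
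$$
\log|\Psi|\le2U+\log\big(Z_c(\sigma)Z_{c'}(\sigma)\big),
$$
with equality at $z=\sigma$. By the Phragm\'en--Lindel\"of principle the inequality holds in the strip. Comparing derivatives along the real axis at $\sigma$ gives $(\Psi'/\Psi)(\sigma)\ge2U'(\sigma)$. Hence
\begin{equation}\label{oesterle}
\log(N_cN_{c'})\le-\frac{Z_c'}{Z_c}(\sigma)-\frac{Z_{c'}'}{Z_{c'}}(\sigma)\le2\Big(\frac{G'}G(\sigma)-U'(\sigma)\Big).
\end{equation}

The right-hand side is additive in the factors of $G$. To compute it, note that the harmonic function with boundary values $\cos(xy)$ has derivative $x\tanh((\sigma-\frac12)x)$ at $\sigma$. The first factor of $G$ does not depend on $F$ and contributes $O_\eps(1)$. The factor $D_F^{z/2}$ contributes $\log D_F$. From $\log|\zeta_v(\sigma+iy)|=\sum_mq_v^{-m\sigma}\cos(my\log q_v)/m$ we see that $\zeta_v$ contributes $-\log w_\sigma(q_v)$. Finally
$$
\log\Big|\frac{\Gamma_\RR(\sigma+iy)}{\Gamma_\RR(\sigma)}\Big|=\int_0^\infty\frac{(\cos xy-1)e^{-\sigma x}}{1-e^{-2x}}\frac{dx}x,
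$$
so each of the $d$ factors $\Gamma_\RR$ contributes
$$
2\frac{\Gamma_\RR'}{\Gamma_\RR}(\sigma)-2\int_0^\infty\frac{e^{-\sigma x}\tanh((\sigma-\frac12)x)}{1-e^{-2x}}\,dx .
$$
As $\sigma\to1$ this tends to $-\log(4\pi e^{\gamma_0})-1=-\log60.8\ldots$, where $\gamma_0$ is Euler's constant.

Thus for small $\eps$ we get from \eqref{oesterle}
$$
1\le N_cN_{c'}\le X:=C_\eps\,D_F\,60^{-d}\prod_{v\in\Sigma}w_\sigma(q_v)^{-1}.
$$
Letting $\Sigma$ grow gives the first claim. Moreover $Z_c(\sigma)+Z_{c'}(\sigma)\ge2(N_cN_{c'})^{-\sigma/2}\ge2X^{-\sigma/2}$, and summing over $c$ gives the second.
\end{proof}

\subsection{Numerical values}

The definitions give
\begin{equation}\label{wlower}
w(q)\ge q^{4/q},\qquad\log w_\sigma(q_v)\ge\frac{4q_v\log q_v}{q_v+1}\log\zeta_v(\sigma),
\end{equation}
the second also for $\sigma=1$. In particular
\begin{equation}\label{zetaw}
\zeta_v(\sigma)^3\le w_\sigma(q_v)^{3/2}\ \text{ if }q_v\ge3,\qquad\zeta_v(\sigma)^5\le w_\sigma(q_v)^{1/2}\ \text{ if }q_v\ge17.
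\end{equation}
For small $q$ we have the following table.
$$
\begin{array}{c|ccccccc}
q&2&3&4&5&7&8&9\\\hline
w(q)^{3/2}>&24&14&10&7.9&5.6&4.9&4.4\\
b(q)\le&20&12.5&9&7.1&4.9&4.3&3.8\\
4q/(q-1)\le&8&6&5.4&5&4.7&4.6&4.5
\end{array}
$$
In the ranges $[11,13]$, $[16,19]$, $[23,32]$ and $[37,\infty[$, the function $b$ is less than $3.1$, $2.1$, $1.5$ and $1$ respectively, while $q^{6/q}$ exceeds $3.2$, $2.5$, $1.9$ and $1$. Therefore
\begin{equation}\label{bw}
b(q)<w(q)^{3/2}\quad\text{for every prime power }q.
\end{equation}

\subsection{Products over places}

Let $\pi_F(Y)\le Yd$ be the number of places with $q_v\le Y$. For each constant $C$ there is a $Y=Y(C,\eps)$ such that
\begin{equation}\label{divisor}
\zeta_F(\sigma)\lesssim2^{\pi_F(Y)},\qquad\prod_vC(1+\log x_v)\le C_\eps^{\pi_F(Y)}\prod_vx_v^\eps
\end{equation}
for any finite family of numbers $x_v\ge q_v/2$, with $C_\eps$ depending also on $C$. The second inequality holds factor by factor. For the first, \eqref{wlower} gives $\zeta_v(\sigma)\le w_\sigma(q_v)^\eps$ when $q_v$ is large, and we apply Proposition \ref{twin}.

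\section{The thin part of congruence orbifolds}\label{last}

For $t\in\oo_F$ such that $t^2-4$ is not a square, let $\rho_t$ be the density of the points moved by at most $R$ by an element of $\Gamma_1$ of trace $t$. Here $\delta=4-t^2$, and $\mathfrak f$ divides $\delta$. Choose a maximal order containing $\so$. Let $H_v$ be the slices of $H$, and $\beta_v$ the supremum of $\omega_v(y_vH_v)$ over $y\in H$. Proposition \ref{mass}, \eqref{volume} and \eqref{slice} give, for $j=2,3$,
\begin{equation}\label{moment}
\rho_t^jV_1\lesssim N(\delta)^{j\eps}\,(2\pi)^{(j-2)d}\,D_F^{3/2-j}\prod_{v\text{ real}}|\delta|_v^{j/2}\prod_{v\text{ finite}}\frac{(\lambda_v\beta_v)^j}{\mu_v(H_v)}.
\end{equation}
Call $v$ \emph{good} if $H_v=\SL_2(\oo_v)$ and $|\delta|_v=1$. By \eqref{good} the factor at a good place is at most $\zeta_v(\sigma)^j$. For $j=2$ we bound the other factors by Proposition \ref{semisimple}(i), and we apply \eqref{divisor} with $x_v=(\mu_v(H_v)|\delta|_v)^{-1}\ge q_v/2$. This yields, for some $Y$ depending only on $\eps$,
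\begin{equation}\label{square}
\rho_t^2V_1\lesssim C_\eps^{\pi_F(Y)}\,D_F^{-1/2}\,N(\delta)^2\prod_{v\text{ real}}|\delta|_v .
\end{equation}

\subsection{Closed geodesics}

Let $\mathcal T$ be the set of traces of loxodromic elements of $\Gamma_1$ with translation length at most $R$. For these, $t^2-4$ is not a square: otherwise $F$ would be imaginary quadratic and contain a unit of infinite order. The estimates of the next lemma are in substance due to Fr\k{a}czyk \cite{Fra}.

\begin{lem}\label{bilu}
Let $\eta,Y>0$ and $t\in\mathcal T$. Each of $\log N(\delta)$, $\sum_{v\text{ real}}\log|\delta|_v$, $\pi_F(Y)$ and $\log|\mathcal T|$ is at most $\eta d+O_{\eta,Y}(R)$.
\end{lem}

\begin{proof}
The set $\mathcal T$ lies in $[-2,2]^{d-2}\times\{|z|\le2e^R\}$, and two of its elements differ by at least $1$ in some coordinate. So the four quantities are bounded above by $O_Y(d+R)$. We may thus assume that $R\le cd$, with $c$ as small as we wish in terms of $\eta$ and $Y$. Write $t=\alpha+\alpha^{-1}$. Then $\alpha$ is a unit of Weil height $O(c)$, and it is not a root of unity.

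Bilu's theorem \cite{Bilu} says that the conjugates of pairwise distinct algebraic numbers of height tending to $0$ equidistribute on the unit circle. Apply it to the bounded continuous function $\max(\log|z^m-1|-m\log^+|z|,-K)$, whose mean on the circle tends to $0$ as $K\to\infty$. For fixed $m$ and small $c$, we find that the sum of $\log|\alpha^m-1|$ over the embeddings of $F(\alpha)$ is at most $\eta d/2+O_{\eta,m}(R)$. This remains true if we omit the embeddings above the complex place, of which there are at most four. As $\delta=-\alpha^{-2}(\alpha^2-1)^2$, the case $m=2$ gives the first two bounds. For $m=\lceil Y^2\rceil!$, every prime of $F(\alpha)$ above a place with $q_v\le Y$ divides $\alpha^m-1$, which gives the third.

For the last bound fix a large integer $K$ and a set $I$ of $\lceil16d/K\rceil$ real places. At $v\in I$ write $t=2\cos\theta_v$ with $\theta_v\in[0,\pi]$, and cut $[0,\pi]$ into $K$ equal intervals. Suppose that $t$ and $t'=\alpha'+\alpha'^{-1}$ in $\mathcal T$ give the same interval at every $v\in I$. Then one of $\alpha\alpha'$ and $\alpha/\alpha'$ lies on the arc $\{e^{i\theta}:|\theta|\le\pi/K\}$ for at least $|I|/2$ of the at most $4d$ embeddings of $F(\alpha,\alpha')$. This proportion is at least twice the measure of the arc. By Bilu's theorem, for small $c$ the number in question belongs to a finite set depending only on $K$. Hence $|\mathcal T|\ll_KK^{16d/K}$, and we take $K$ large.
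\end{proof}

We apply the lemma with $\eta$ small in terms of $\eps$, and sum the bound \eqref{square} for $\rho_t$ over $\mathcal T$. Since $V_1\ge V$ we obtain the following.

\begin{prop}\label{loxodromic}
The points moved by at most $R$ by a loxodromic element of $\Gamma_1$ have density $\lesssim D_F^{-1/4}V^{-1/2}$.
\end{prop}

\subsection{Singular locus}

Call an elliptic element of $\Gamma$ \emph{cuspidal} if its lifts to $A^\times$ have their eigenvalues in $F$. This happens only when $A=M_2(F)$.

\begin{prop}\label{elliptic}
The points moved by at most $R$ by a non-cuspidal element of $\Gamma$ of prime order have density $\lesssim\min(V^{-1/3},\,C_\eps^dV^{-1/2})$.
\end{prop}

Such an order $\ell$ is at most $2d+1$, so we may fix it. We first explain how to pass from $\sigma$ to $1$ in the products below. There are $O(d)$ places with $q_v\le100$ or $v\mid2\ell$, which we call \emph{small}. Uniformly in $q_v$ we have $\lambda_v\le1+O(\eps)$, $\zeta_v(\sigma)\le\zeta_v(1)$ and $w(q_v)\le(1+O(\eps))w_\sigma(q_v)$. So at the small places we may put $\sigma=1$ and $\lambda_v=1$, at a total cost $e^{O(\eps d)}\lesssim1$. At the other places we use \eqref{zetaw} if $v$ is good, and otherwise
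\begin{equation}\label{large}
\lambda_v^3\,\zeta_v(\sigma)^2\,b(q_v)<1\le w_\sigma(q_v)\qquad(q_v>100).
\end{equation}

\subsubsection{Odd order}

An element of odd order $\ell$ comes from $\Gamma_1$, because $S$ is a $2$-group. There are $O(d)$ possible traces $t$, and $\delta=2-\theta-\theta^{-1}$ for a primitive $\ell$-th root of unity $\theta$. So $\delta$ is a unit away from $\ell$, and
$$
N(\delta)=\ell^{2d/(\ell-1)}\le3^d,\qquad\prod_{v\text{ real}}|\delta|_v\le\ell^4N(\delta).
$$
The bound $\rho_t\lesssim C_\eps^dV^{-1/2}$ follows from \eqref{square}. By \eqref{moment} and Proposition \ref{twin},
$$
\rho_t^3V_1\lesssim\Big(\frac{2\pi\cdot27}{60^{3/2}}\Big)^d\prod_{v\text{ finite}}\frac{|\delta|_v^{3/2}(\lambda_v\beta_v)^3}{\mu_v(H_v)\,w_\sigma(q_v)^{3/2}}.
$$
For $v\nmid\ell$ the factor is at most $1$. At good places this follows from \eqref{zetaw}, or from $2^3<w(2)^{3/2}$ if $q_v=2$. At the others it follows from Proposition \ref{semisimple}(ii), \eqref{bw} and \eqref{large}.

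For $v\mid\ell$ the factor is at most $24/w(q_v)^{3/2}$ by Proposition \ref{semisimple}(i). We claim that this is at most $2.5^{d_v}$, where $d_v=[F_v:\QQ_\ell]$. This is clear if $d_v\ge4$. The ramification index of $v$ is a multiple of $(\ell-1)/2$, so for $d_v=1,2,3$ we have $q_v\le3,9,27$ respectively. Then $w(q_v)^{3/2}>14,\ 4.4,\ 1.9$, which proves the claim. Therefore
$$
\rho_t^3V_1\lesssim\big(2\pi\cdot27\cdot2.5/60^{3/2}\big)^d\le0.92^d\le1 .
$$

\subsubsection{Order two}

For each $s\in S$ choose $\gamma_s\in A^\times$ representing an element of $\Gamma$ with norm in the class $s$. The involutions of $\Gamma$ are represented by the elements of trace zero in the cosets $\gamma_s\Gamma_1$. They are non-cuspidal when $-s$ is not a square. Now $\delta=4$, and the conductor of the character $\chi_s$ of $F(\sqrt{-s})$ has norm at most $4^d\prod_Tq_v$. Let $\rho$ be the density to be estimated. Proposition \ref{mass} and \eqref{volume} give, for $j=2,3$,
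\begin{equation}\label{inv1}
\rho^jV\lesssim\Big(\frac{(4\pi)^j}{4\pi^2}\Big)^dD_F^{3/2-j}\,\frac{\Theta^j}{|S|\mu(H)},\qquad
\Theta=\sum_{s\in S,\ s\ne-1}\omega^{\chi_s}(\gamma_sH).
\end{equation}

Let $\Sigma$ consist of $T$, the places above $2$ and the places with $q_v\le9$. At these places we pass to the adjoint group. Changing signs preserves the condition $\tr=0$. So replacing $H$ by $H\cdot\{\pm1\}^\Sigma$ multiplies $\Theta$ and $\mu(H)$ by the same integer, and does not decrease the right-hand side of \eqref{inv1}. We make this replacement.

Let $P_1$ be the image of $H$ in $\prod_\Sigma\mathcal K_v$, and $P$ the image of $\bigcup_s\gamma_sH$. Both are open subgroups, and $s\mapsto\gamma_sP_1$ is a homomorphism of $S$ onto $P/P_1$. Let $S'$ be its kernel. An element $s\in S'$ is a square at all places of $\Sigma$, is positive at the real places, and has even valuation at the remaining finite places, which are odd. So $F(\sqrt s)/F$ is everywhere unramified and split at $\Sigma$. By class field theory $|S'|\le h_\Sigma$.

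Let $P_v$ (for $v\in\Sigma$) be the slices of $P$. Let $H_v$ (for $v\notin\Sigma$) be the slices of the group of elements of $H$ which are trivial at $\Sigma$. Put $n_v=2/|2|_v$. The projection of $\gamma_sH$ to $\prod_\Sigma A_v$ is the full preimage of $\gamma_sP_1$ among the elements of norm $\nr\gamma_s$. Each coset of $P_1$ in $P$ arises from $|S'|$ values of $s$. So \eqref{push} and \eqref{slice} give
\begin{equation}\label{inv2}
|S|\mu(H)=|S'|\prod_{v\in\Sigma}n_v\tilde\mu_v(P_v)\prod_{v\notin\Sigma}\mu_v(H_v),\qquad
\Theta\le|S'|\prod_{v\in\Sigma}n_v\beta_v^*\prod_{v\notin\Sigma}\beta_v^* .
\end{equation}
Here $\beta_v^*$ is the supremum, over $s$ and over the relevant cosets, of $\lambda_v\tilde\omega_v(yP_v)$ if $v\in\Sigma$ and of $\lambda_v\omega_v(yH_v)$ if $v\notin\Sigma$. In the first case Proposition \ref{adjoint} applies. In the second $y$ can be rescaled into $\GL_2(\oo_v)$, and Proposition \ref{semisimple} or \eqref{good} applies with $|\delta|_v=1$. Note that $\prod_\Sigma n_v=2^{d+|\Sigma|}$.

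Take $j=2$. We use \eqref{divisor} with $x_v=q_v/\tilde\mu_v(P_v)$ on $\Sigma$, and $x_v=1/\mu_v(H_v)$ at the other places which are not good. The product of these numbers is $\ll V^{O(1)}$ by \eqref{inv2} and Lemma \ref{poly}. With Proposition \ref{twin} we get
$$
\rho^2V\lesssim C_\eps^d\,D_F^{-1/2}h_\Sigma\,\zeta_F(\sigma)^2\lesssim C_\eps^d .
$$

Take $j=3$. We bound $|S'|^2$ by the second inequality of Proposition \ref{twin}, and the remaining factor $D_F^{-1/2}$ by the first. This gives
$$
\rho^3V\lesssim\Big(\frac{64\pi}{60^{3/2}}\Big)^d
\prod_{v\in\Sigma}\frac{4\beta_v^{*3}}{\tilde\mu_v(P_v)\,w_\sigma(q_v)^{3/2}}
\prod_{v\notin\Sigma}\frac{\zeta_v(\sigma)^2\beta_v^{*3}}{\mu_v(H_v)\,w_\sigma(q_v)^{1/2}}.
$$
At places which are not small the factors are at most $1$, by \eqref{zetaw} and \eqref{large}. At the small places, with $q=q_v$, we have the following bounds.
\begin{itemize}
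\item If $v\in T$ the factor is at most $1$, by \eqref{bw}.
\item If $v\in\Sigma\setminus T$, the table bounds the factor by $1$ for $q\le8$ and by $1.1$ for $q=9$. For $q=2^f\ge16$ it is at most $64/15<1.44^f$.
\item If $v\notin\Sigma$ then $q\ge11$ is odd and the factor is at most
$$
\frac{(1-1/q)^{-2}}{w(q)^{1/2}}\max\Big\{\frac{(1+1/q)^2}{1-1/q},\ \frac4{\sqrt q}+\frac{12}{q^2}\Big\}.
$$
For $q=11,13$ this is at most $1.6/q^{2/q}<1.1$. For $q\ge17$ the maximum is at most $(1-1/q)^{-3}$, so the factor is at most $1$ by \eqref{zetaw}.
\end{itemize}
The residue degrees above $2$ sum to at most $d$, and each of the norms $9,11,13$ occurs at most $d$ times. Hence
$$
\rho^3V\lesssim\big(64\pi\cdot1.44\cdot1.1^3/60^{3/2}\big)^d\le0.83^d\le1 .
$$
This finishes the proof of Proposition \ref{elliptic}. \qed

\subsection{Unipotent elements and cusps}

Here $A=M_2(F)$ and $d=2$. The unipotent elements of $\Gamma_1$ fixing a cusp form a lattice $\Lambda\subset\CC$, defined up to scaling. Following \cite{Rai} we put $\tau(\Lambda)=\vol(\CC/\Lambda)/\alpha_1(\Lambda)^2\ge\sqrt3/2$, where $\alpha_1$ is the length of a shortest vector. Let $\tau$ be the sum of the $\tau(\Lambda)$ over the cusps of $\Gamma_1$.

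\begin{prop}\label{cusps}
We have $\tau\lesssim V^{2/3}$, and $\tau\lesssim V^{1/3}$ if $H=\prod_v\so_v^1$. The points moved by at most $R$ by a parabolic or a cuspidal elliptic element of $\Gamma$ project to a subset of $M$ of volume $\lesssim\tau$.
\end{prop}

\begin{proof}
By genus theory $h_F^{(2)}\lesssim1$, so $V_1\lesssim V$ by \eqref{sizeS} and \eqref{divisor}. Choose an $\oo_F$-lattice $L$ with $\so\subset\operatorname{End}(L)$. Let $I$ be the index of $\Gamma_1$ in $\SL(L)$, so that $V_1\asymp D_F^{3/2}I$.

\emph{The sum over cusps.} The cusps of $\SL(L)$ are given by decompositions $L=\mathfrak b_i\oplus\mathfrak c_i$, where $\mathfrak b_i$ runs over the class group and the class of $\mathfrak b_i\mathfrak c_i$ is fixed. The unipotent elements fixing the $i$-th cusp are the $u_i(z)=\left(\begin{smallmatrix}1&z\\0&1\end{smallmatrix}\right)$ with $z\in\fa_i=\mathfrak b_i\mathfrak c_i^{-1}$. For $x\in\SL(L)/\Gamma_1$ put $\Lambda_{i,x}=\{z\in\fa_i:u_i(z)x=x\}$. Each cusp of $\Gamma_1$ is represented by some pair $(i,x)$, and then by the whole $u_i(\fa_i)$-orbit of $x$, which has $[\fa_i:\Lambda_{i,x}]$ elements. Thus
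$$
\tau\le\sum_{i,x}\frac{D_F^{1/2}N\fa_i}{\alpha_1(\Lambda_{i,x})^2}.
$$
For a shortest vector $z$ of $\Lambda_{i,x}$, the integral ideal $\fn=z\fa_i^{-1}$ has norm at most $D_F^{1/2}I$ by Minkowski's theorem. A given $\fn$ comes from at most $6h_F^{(2)}$ pairs $(i,z)$. Let $T'$ be the set of places where the slice $H_v$ differs from $\SL(L_v)$. By \eqref{slice} and Proposition \ref{unipotent}, $u_i(z)$ fixes at most $I\prod_{T'}16\,\bar a(H_v)|\fn|_v^{-1}$ points $x$. Moreover
$$
\sum_{N\fn\le D_F^{1/2}I}\frac1{N\fn}\prod_{v\in T'}|\fn|_v^{-1}\le(D_FI)^\eps\,\zeta_F(\sigma)\prod_{v\in T'}(1-q_v^{-\eps})^{-1}\lesssim1
$$
by \eqref{divisor}. Hence $\tau\lesssim D_F^{1/2}I\prod_{T'}16\,\bar a(H_v)$. By Proposition \ref{unipotent} and \eqref{divisor} this is $\lesssim D_F^{1/2}I^{2/3}\lesssim V^{2/3}$. If $H=\prod\so_v^1$ then the $H_v$ for $v\in T'$ are Iwahori subgroups, and we get $\tau\lesssim D_F^{1/2}\lesssim V^{1/3}$.

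\emph{The thin part.} The points moved by at most $R$ by a non-trivial element of $\Lambda$ form a horoball, whose quotient by $\Lambda$ has volume at most $e^R\tau(\Lambda)$. Every parabolic element of $\Gamma$ lifts to a unipotent element of $\Gamma_1$, so the parabolic elements contribute at most $e^R\tau$.

The axis of a cuspidal elliptic element ends in a cusp of $M$. A cusp cross-section has at most four cone points, so there are $O(\tau)$ such axes modulo $\Gamma$. Take one of them, and a basis of $F^2$ in which the element is $\operatorname{diag}(\theta,1)$, with $\theta\ne1$ a root of unity. This matrix normalises $\so$ and has unit determinant, so it preserves $L$. Hence $(1-\theta)L$ is contained in the sum of the intersections of $L$ with the two coordinate axes. It follows that the upper and lower unipotent subgroups of $\SL(L)$ correspond to ideals $\fa,\fa'$ with $N(\fa\fa')\le N(1-\theta)^2\le16$. By Minkowski's theorem, $\Gamma_1$ contains upper and lower unipotent elements with non-zero entries $z,z'$ such that $|zz'|\le4D_F^{1/2}I$.

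The points moved by at most $R$ by a rotation of order at most $6$ lie in a tube of radius $O(R)$ around its axis. Outside a segment of this tube of length $\log^+|zz'|+O(R)$, one of our two unipotent elements moves every point by at most $1$, so these points have already been counted. The segment has volume $\lesssim1$.
\end{proof}

\subsection{Proof of Theorems \ref{Main1} and \ref{Main2}}

\subsubsection{Upper bounds}

A point of $\HH^3$ above $M_{\le R}$ is moved by at most $2R$ by some $\gamma\ne1$ in $\Gamma$. If $\gamma$ is loxodromic then $\gamma^2$ comes from $\Gamma_1$, and moves the point by at most $4R$. If $\gamma$ has finite order $m$ then $\varphi(m)\le2d$, so $m\le8d^2$. A rotation of angle $\phi$ moves a point at distance $r$ from its axis by $2\operatorname{arsinh}(\sin(\phi/2)\sinh r)$. So a power of $\gamma$ of prime order moves our point by at most $2R+2\log m$.

We may therefore apply Propositions \ref{loxodromic}, \ref{elliptic} and \ref{cusps} with $4R+2\log(8d^2)$ in place of $R$. This does not change the meaning of $\lesssim$, and we get $\vol M_{\le R}\lesssim V^{2/3}$. If $M$ is compact or $\Gamma$ is maximal, the same propositions give $\vol M_{\le R}\lesssim C_\eps^dV^{1/2}$. If $M$ is a compact manifold only loxodromic elements occur, and we get $\vol M_{\le R}\lesssim D_F^{-1/4}V^{1/2}$. As $\eps$ is arbitrarily small, these are the stated bounds.

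\subsubsection{Optimality}\label{optimal}

The principal congruence subgroup of $\SL_2(\ZZ[i])$ of level a rational prime $p$ has index $\asymp p^6$ and $\asymp p^4$ cusps. For fixed $R$, disjoint horoball neighbourhoods of these cusps each contribute a volume $\gg1$ to the thin part. So $\vol M_{\le R}\gg(\vol M)^{2/3}$ along this sequence.

For compact manifolds, fix $F$ of any degree $d\ge2$ and a division algebra $A$. Fix a torsion-free group $\Gamma^{(0)}=A^1\cap H_0$ and an element $\gamma\ne1$ in it. Choose a large prime $p$ which splits completely in $F(\gamma)$. Then $\Gamma^{(0)}$ is dense in $\SL_2(\ZZ_p)^d$, and we may assume that $\gamma$ is diagonal in each factor. Let $B_n\subset\SL_2(\ZZ/p^n)^d$ be generated by $\gamma$ and the upper unipotent subgroup, and let $\Gamma^{(n)}$ be its preimage in $\Gamma^{(0)}$.

The order of $\gamma$ modulo $p^n$ is $\asymp p^n$, so $\Gamma^{(n)}$ has index $\asymp p^{n(2d-1)}$. The element $\gamma$ fixes all cosets $aB_n$ with $a$ diagonal, and there are $\asymp p^{n(d-1)}$ of them. Take a ball of $\HH^3$ which embeds in $\Gamma^{(0)}\bs\HH^3$, and an $R\ge1$ such that $\gamma$ moves its points by at most $2R$. Each fixed coset gives a different lift of this ball to $M_n=\Gamma^{(n)}\bs\HH^3$, and this lift lies in the $R$-thin part. Hence
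$$
\vol(M_n)_{\le R}\gg(\vol M_n)^{(d-1)/(2d-1)}\qquad(n\to\infty).
$$
Since $d$ is arbitrary, no exponent below $1/2$ is possible in Theorem \ref{Main2}(i). \qed

\end{document}
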